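\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Span}{span}

\title{The optimal growth exponent of $\SL_2$ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

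\begin{document}
\maketitle

\begin{abstract}
Extending a theorem of Helfgott, Dinai proved that generating sets $A$ of $G=\SL_2(\F_q)$ satisfy $|A\cdot A\cdot A|\ge\min\{|A|^{1+\eps},|G|\}$ for some $\eps>0$ independent of the field. We show that the optimal exponent is $9/8$. Every generating set larger than an absolute constant satisfies
\[
|A\cdot A\cdot A|\ge\min\{\tfrac12|A|^{9/8},|G|\},
\]
and this is false with $5$ in place of $\frac12$. The lower bound comes from the stronger growth estimate $|A\cdot A\cdot A|\gg\min\{|A|^{6/5},|G|\}$. The best previous exponent was $21/20$, for symmetric sets over prime fields. The extremal sets are built from Lagrangian subspaces. They also show that Gowers' bound $O(|G|^{8/9})$ for product-free sets has the right order of magnitude when $q$ is an odd cube.
\end{abstract}

\section{Introduction}

\subsection{Background}

For a subset $A$ of a group, write $A^{(n)}$ for the set of products of $n$ elements of $A$. Helfgott \cite{He} discovered that generating sets of $\SL_2(\F_p)$ grow under triple products, and deduced Babai's conjecture on poly-logarithmic diameter for these groups. Dinai \cite{Di} extended this to all finite fields (see also Varj\'u \cite{Va}). His main theorem gives an absolute $\eps>0$ such that
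\begin{equation}\label{eq:dinai}
|A^{(3)}|\ge\min\{|A|^{1+\eps},|G|\}
\end{equation}
for generating sets $A$ of $G=\SL_2(\F_q)$.\footnote{The smallest cases have to be left out: the set $A$ of involutions in $\SL_2(\F_2)\cong S_3$ has $A^{(3)}=A$. As in \cite{RS}, we study the exponent for sets larger than a constant.} Breuillard, Green and Tao \cite{BGT} and Pyber and Szab\'o \cite{PS} proved analogous theorems for simple groups of Lie type of bounded rank.

The value of $\eps$ has been studied mainly for symmetric sets over prime fields. Kowalski \cite{Ko} obtained $\eps=1/3024$. Rudnev and Shkredov \cite{RS} showed that a large symmetric generating set of $\SL_2(\F_p)$ has either $A^{(3)}=G$ or $|A^{(3)}|\gg|A|^{1+1/20}$, and this is the best bound that we know of. In the other direction, Button and Roney-Dougal \cite{BR} showed that $\eps\le(\log_27-1)/6\approx0.3012$, and suggested that this may be the true value for prime fields.

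Inequality \eqref{eq:dinai} says in particular that $A^{(3)}=G$ once $|A|\ge|G|^{1/(1+\eps)}$. By work of Gowers \cite{Go} and Nikolov and Pyber \cite{NP}, it is enough that $|A|\ge2|G|^{8/9}$. The same argument bounds the size of \emph{product-free} sets, which are the sets containing no solution of $ab=c$. Kedlaya \cite{Ke1} constructed product-free sets of size $\gg|G|^{5/6}$. In \cite{Ke2} he showed that Gowers' inequality is sharp for three different sets of unequal sizes, and raised the question whether it can be improved for a single set.

\subsection{Main results}

Our main result determines the exponent in \eqref{eq:dinai}.

\begin{thm}[See \S\ref{sec:main}]\label{thm:main}
There exists an absolute constant $C$ such that the following holds for $G=\SL_2(\F_q)$.
\begin{enumerate}
\item[(a)] For every $q$, every generating set $A$ of $G$ with $|A|\ge C$ satisfies
\[
|A^{(3)}|\ge\min\{\tfrac12|A|^{9/8},|G|\}.
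\]
\item[(b)] If $q\ge C$ is an odd cube, then $G$ has a generating set $A=A^{-1}$ with $1\in A$, $|A|\gg|G|^{8/9}$ and
\[
|A^{(3)}|<\min\{5|A|^{9/8},|G|\}.
\]
\end{enumerate}
\end{thm}

Thus for every $\eps<1/8$, inequality \eqref{eq:dinai} holds for all sufficiently large generating sets over all finite fields. For every $\eps>1/8$ it fails for arbitrarily large ones.

The obstruction in (b) concerns only the covering of the last few elements of $G$. Until a positive proportion of $G$ is reached, growth is faster.

\begin{thm}[See \S\ref{sec:main}]\label{thm:growth}
There exists an absolute constant $c>0$ such that for every $q$, every generating set $A$ of $G=\SL_2(\F_q)$ satisfies
\[
|A^{(3)}|\ge c\min\{|A|^{6/5},|G|\}.
\]
\end{thm}

No symmetry is assumed in Theorems \ref{thm:main}(a) and \ref{thm:growth}. Both hold also for $\PSL_2(\F_q)$, by passing to preimages. The construction behind Theorem \ref{thm:main}(b) answers Kedlaya's question as well.

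\begin{thm}[See \S\ref{sec:main}]\label{thm:pf}
If $q$ is an odd cube, then the largest product-free subset of $G=\SL_2(\F_q)$ has size $\Theta(|G|^{8/9})$. The same holds for $G=\PSL_2(\F_q)$ if moreover $q\equiv1\pmod4$.
\end{thm}

\subsection{Organization of the manuscript}

Notation and quoted results are in \S\ref{sec:prelim}. Sets of size at least $10^4q^2$ are treated in \S\ref{sec:large}, using the fact that $ab$ and $ba$ are conjugate.

Smaller sets are treated in \S\ref{sec:growth}. There we follow the pivoting strategy of \cite{BGT,PS}, which grew out of Helfgott's work and is also used in \cite{Ko,RS}: one studies the family of tori that meet $AA^{-1}$ non-trivially. In those arguments the dimensional estimates and the pivoting step involve long products of $A$, which lowers the exponent. We prove the dimensional estimate inside $A^{(3)}$ itself. We then ask only that the family of tori be \emph{almost} invariant under conjugation, and this costs nothing in the exponent.

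The extremal sets are constructed in \S\ref{sec:example}, which is independent of \S\S\ref{sec:large}--\ref{sec:growth}. The theorems are deduced in \S\ref{sec:main}, and \S\ref{sec:questions} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

Throughout, $q$ is a power of a prime $p$, $G=\SL_2(\F_q)$, and $\Fb$ is an algebraic closure of $\F_q$. The constants implied by $O$, $\Theta$, $\ll$ and $\gg$ are absolute.

The group $\SL_2(\Fb)$ acts on $\PP^1=\PP^1(\Fb)$, and an element is determined up to sign by its values at three distinct points. The stabilizer of a set of one or two points is solvable, so $G$ preserves no such set if $q\ge4$.

\begin{defn}
A \emph{torus} is the pointwise stabilizer in $\SL_2(\Fb)$ of two distinct points of $\PP^1$. A \emph{Borel coset} is a set $\{g\in\SL_2(\Fb):g\xi=\zeta\}$ with $\xi,\zeta\in\PP^1$. For $A\subseteq G$, let $\beta(A)$ be the largest number of elements of $A$ in a Borel coset. An element $s$ is \emph{generic} if $\Tr(s)\notin\{0,2,-2\}$.
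\end{defn}

Distinct tori meet in $\{\pm1\}$. A generic element lies in exactly one torus, namely its centralizer. A torus has at most four non-generic elements, the solutions of $t^4=1$. We write $|AT/T|$ for the number of left cosets of $T$ that meet $A$.

The bilinear form $\Tr(xy)$ on $\M_2(\Fb)$ is non-degenerate, and inversion on $\SL_2(\Fb)$ is the restriction of a linear automorphism of $\M_2(\Fb)$. The centralizer of a non-scalar matrix $x$ is $\Span(1,x)$.

\begin{fact}\label{fact:linear}
\begin{enumerate}
\item[(a)] The intersection of $\SL_2(\Fb)$ with a two-dimensional subspace of $\M_2(\Fb)$ lies in a Borel coset.
\item[(b)] If $\det(1+\lambda w)=1$ for three values of $\lambda$, then $w$ is nilpotent.
\item[(c)] If $w\ne0$ is nilpotent, $y\in\SL_2(\Fb)$ and $\Tr(yw)=0$, then $y$ fixes the point $\ker w\in\PP^1$.
\end{enumerate}
\end{fact}

\begin{proof}
(a) We may write the subspace as $\Span(a,x)$ with $a$ invertible. If $\xi$ is an eigenline of $a^{-1}x$, then all its invertible elements send $\xi$ to $a\xi$.
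(b) We have $\det(1+\lambda w)=1+\lambda\Tr(w)+\lambda^2\det(w)$.
(c) In a basis where $w=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, the lower left entry of $y$ is $\Tr(yw)$.
\end{proof}

\subsection{Tools from the literature}

By a theorem of Frobenius, every non-trivial complex representation of $G$ has degree at least
\[
M:=(q-1)/2 .
\]
In particular, every proper subgroup of $G$ has index greater than $M$. We use the following two consequences of this degree bound.

\begin{thm}[Gowers \cite{Go}; Babai--Nikolov--Pyber \cite{BNP}]\label{thm:gowers}
Let $X,Y,Z\subseteq G$.
\begin{enumerate}
\item[(a)] If $XY\cap Z=\emptyset$, then $|X||Y||Z|\le|G|^3/M$.
\item[(b)] $|XY|\ge\frac12\min\{M|X||Y|/|G|,\,|G|\}$.
\end{enumerate}
\end{thm}

We also use the known growth theorem. The value of its exponent affects only our constants.

\begin{thm}[{Dinai \cite{Di}; see also \cite{PS}}]\label{thm:weak}
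There exist absolute constants $\eps_0,C_0>0$ with the following property. If $X$ generates a simple group $H\cong\PSL_2(\F_r)$ and $|X|\ge C_0$, then $X^{(3)}=H$ or $|X^{(3)}|\ge|X|^{1+\eps_0}$.
\end{thm}

\begin{thm}[{Dickson; see \cite[Theorem 2.47(b)]{DDT}}]\label{thm:dickson}
Let $H$ be a finite subgroup of $\PGL_2(\Fb)$ with $|H|>60$ which preserves no set of one or two points of $\PP^1$. Then $H$ is conjugate to $\PSL_2(\F_r)$ or to $\PGL_2(\F_r)$ for some power $r$ of $p$.
\end{thm}

We record two standard properties of these subgroups.

\begin{fact}\label{fact:subfield}
Let $K$ be a conjugate of $\PGL_2(\F_r)$ in $\PGL_2(\Fb)$.
\begin{enumerate}
\item[(a)] The stabilizer in $K$ of a set of two points of $\PP^1$ has order at most $2(r+1)$.
\item[(b)] If $g\in\PGL_2(\Fb)\setminus K$, then $|K\cap gKg^{-1}|\le2(r+1)$.
\end{enumerate}
\end{fact}

\begin{proof}
We may take $K=\PGL_2(\F_r)$, the group of fixed points of the $r$-th power Frobenius map $\phi$.

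(a) The pointwise stabilizer embeds in $\Fb^\times$, so it is cyclic, and the elements of $K$ have order at most $r+1$.

(b) If $h$ and $g^{-1}hg$ are both fixed by $\phi$, then $h$ commutes with $z=\phi(g)g^{-1}\ne1$. If $z$ has two fixed points, we apply (a). Otherwise $z$ is a translation in a suitable coordinate, and its centralizer consists of translations. Then $K\cap gKg^{-1}$ is a $p$-subgroup of $K$, and has order at most $r$.
\end{proof}

\section{Growth of large subsets}\label{sec:large}

The two lemmas of this section are second moment estimates of a familiar kind (cf.\ Hart and Iosevich \cite{HI} for the first and Vinh \cite{Vi} for the second).

\begin{lem}\label{lem:traces}
Let $A\subseteq G$ with $N=|A|\ge q^2$, and let $\nu(t)$ be the number of pairs $(a,b)\in A\times A$ with $\Tr(ab)=t$. Then $\sum_t\nu(t)^2\le3N^4/q$.
\end{lem}

\begin{proof}
For $x\in\M_2(\F_q)$ put
\[
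V(x)=|\{(b,b')\in A\times A:\Tr(xb)=\Tr(xb')\}|-N^2/q .
\]
By Cauchy--Schwarz, $V(x)\ge0$. Separating the pairs with $b=b'$ gives
\[
\sum_xV(x)=Nq^4+(N^2-N)q^3-N^2q^3=Nq^3(q-1).
\]
We have $V(\lambda x)=V(x)$ for $\lambda\in\F_q^\times$, and a matrix has at most two expressions as $\lambda a$ with $\lambda\in\F_q^\times$, $a\in A$. Hence $\sum_{a\in A}V(a)\le2Nq^3$. By Cauchy--Schwarz in the variable $a$,
\[
\sum_t\nu(t)^2\le N\sum_{a\in A}\big(N^2/q+V(a)\big)\le N^4/q+2N^2q^3\le3N^4/q.\qedhere
\]
\end{proof}

Let $\PP^3$ be the projective space of $\M_2(\F_q)$. The natural map $G\to\PP^3$ identifies $g$ only with $-g$.

\begin{lem}\label{lem:lines}
Let $A\subseteq G$ with $N=|A|\ge2q^2$, and let $P$ be its image in $\PP^3$. Call a line $\ell\subseteq\PP^3$ \emph{heavy} if $|\ell\cap P|>2N/q^2$. Then there are at most $16qN^{3/2}$ pairs $(a,b)\in A\times A$ for which $a$ and $b^{-1}$ lie on a common heavy line.
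\end{lem}

\begin{proof}
Let $P'$ be the image of $A^{-1}$, and let $n=|P|=|P'|\le N$. There are $(q^2+1)(q^2+q+1)$ lines, and each point lies on $q^2+q+1$ of them. So the mean of $|\ell\cap P|$ is $m=n/(q^2+1)$, and
\[
\sum_\ell|\ell\cap P|^2=\sum_\ell|\ell\cap P'|^2=n^2+(q^2+q)n\le2N^2 .
\]
Since $\sum_\ell m^2\ge n^2$, we get $\sum_\ell(|\ell\cap P|-m)^2\le2q^2N$. A heavy line has $|\ell\cap P|\ge2m$, so $\sum_{\ell\text{ heavy}}|\ell\cap P|^2\le8q^2N$. By Cauchy--Schwarz, the number of pairs in question is at most
\[
4\sum_{\ell\text{ heavy}}|\ell\cap P||\ell\cap P'|\le4(8q^2N\cdot2N^2)^{1/2}=16qN^{3/2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:large}
Let $A\subseteq G$ with $|A|\ge10^4q^2$. Then
\[
|A^{(2)}|\gg(|A|q^3)^{1/2}\qquad\text{and}\qquad|A^{(3)}|\gg\min\{|A|^{5/4},|G|\}.
\]
\end{prop}

\begin{proof}
Put $N=|A|$ and $X=A^{(2)}$. Call $t\in\F_q$ \emph{popular} if more than $48|X|/q$ elements of $X$ have trace $t$. There are at most $q/48$ popular values. Remove from $A\times A$ the following pairs $(a,b)$:
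\begin{itemize}
\item those with $ab=\pm1$, which number at most $2N$;
\item those with $\Tr(ab)$ popular, which number at most $(\frac q{48}\cdot\frac{3N^4}q)^{1/2}=N^2/4$ by Lemma \ref{lem:traces};
\item those counted in Lemma \ref{lem:lines}, which number at most $0.16N^2$.
\end{itemize}
At least $N^2/2$ pairs remain. On them consider the map $(a,b)\mapsto(ab,ba)\in X\times X$. The two coordinates have the same trace, which is not popular, so the image has at most $48|X|^2/q$ elements.

Suppose that $(a',b')$ has the same image as $(a,b)$, and put $x=ab$. Then $a'^{-1}xa'=a^{-1}xa$, so $a'a^{-1}$ commutes with the non-scalar matrix $x^{-1}$. Therefore
\[
a'\in\Span(1,x^{-1})\,a=\Span(a,b^{-1}).
\]
This line of $\PP^3$ is not heavy, and $a'$ determines $b'$. So each fibre has at most $4N/q^2$ elements. We conclude that $N^2/2\le192N|X|^2/q^3$, which is the first claim.

Theorem \ref{thm:gowers}(b) now gives $|XA|\gg\min\{N^{3/2}q^{-1/2},|G|\}$. The second claim follows because $q^{1/2}\le N^{1/4}$.
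\end{proof}

\section{Growth properties of $\SL_2(\F_q)$}\label{sec:growth}

\subsection{Avoiding Borel cosets}

\begin{lem}\label{lem:torus}
Let $q\ge4$ and let $A$ generate $G$. If a left coset of a torus contains $m$ elements of $A$, then $|A^{(3)}|\ge m^2/4$.
\end{lem}

\begin{proof}
We may assume $m>4$. Let $A_1=A\cap xT$ have $m$ elements, let $P$ be the pair of points fixed by $T$, and let $Q=xP$.

Suppose that $gQ=P$ for all $g\in A$. Then $Q\ne P$, since $A$ generates $G$. The elements of $A_1$ have prescribed values on $P$, and have only two possible values at a point of $Q\setminus P$. This gives $m\le4$, a contradiction.

So there is $g\in A$ with $gQ\ne P$. If $agb=a'gb'$ with $a,a',b,b'\in A_1$, then $a'^{-1}a=gb'b^{-1}g^{-1}$ fixes every point of $P\cup gQ$, and hence $a'=\pm a$. Thus $|A_1gA_1|\ge m^2/2$.
\end{proof}

\begin{lem}\label{lem:borel}
If $A$ generates $G$, then $\beta(A)\ll|A^{(3)}|^{2/3}$.
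\end{lem}

\begin{proof}
We may assume $q\ge4$. Let $A_0=\{a\in A:a\xi=\zeta\}$ have $n=\beta(A)$ elements. If every $g\in A$ sends $\zeta$ to $\xi$, then $\zeta\ne\xi$ and $A_0$ lies in a coset of a torus, so Lemma \ref{lem:torus} applies.

Otherwise choose $g\in A$ with $g\zeta\ne\xi$, and put
\[
\eta=g\zeta\ne\xi,\qquad\eta'=g^{-1}\xi\ne\zeta .
\]
The elements $a\in A_0$ with $a\eta=\eta'$ lie in a coset of a torus. By Lemma \ref{lem:torus} we may assume that there are at most $n/2$ of them. For any other $a\in A_0$ the points $\xi,\eta,a^{-1}\eta'$ are distinct, so the pair $(a\eta,a^{-1}\eta')$ determines $a$ up to sign. Hence
\[
|A_0\eta|\,|A_0^{-1}\eta'|\ge n/4 .
\]
For $a,b\in A_0$ we have $agb\,\xi=a\eta$. So the sets $agA_0$ with different values of $a\eta$ are disjoint, and $|A_0gA_0|\ge n|A_0\eta|$. In the same way, $(agb)^{-1}\zeta=b^{-1}\eta'$ gives $|A_0gA_0|\ge n|A_0^{-1}\eta'|$. Multiplying the two bounds, we get $|A^{(3)}|^2\ge n^3/4$.
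\end{proof}

\begin{lem}\label{lem:generic}
If $A\subseteq G$ and $|A|>27\beta(A)$, then $AA^{-1}$ contains a generic element.
\end{lem}

\begin{proof}
By Fact \ref{fact:linear}(a), $A$ contains linearly independent elements $b_1,b_2,b_3$. The fibres of the linear map $x\mapsto(\Tr(xb_i^{-1}))_{i=1}^3$ are affine lines. By Fact \ref{fact:linear}(a) again, each of them contains at most $\beta(A)$ elements of $A$. So the image of $A$ is not contained in $\{0,2,-2\}^3$.
\end{proof}

\subsection{Counting conjugates inside the triple product}

The next estimate is the source of the exponent $6/5$. Its proof counts triples of neighbours in a graph, in the manner of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST}.

\begin{prop}\label{prop:conj}
Let $A$ generate $G$, and let $T$ be a torus containing a generic element of $AA^{-1}$. Then
\[
|AT/T|\ll\frac{|A^{(3)}|^{5/3}}{|A|}.
\]
\end{prop}

\begin{proof}
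Let $s=g_2g_1^{-1}\in T$ be generic, with $g_1,g_2\in A$. Put
\[
D=A^{(3)},\qquad Y=\{asa^{-1}:a\in A\},\qquad\beta=\beta(A),\qquad\Delta=|A||Y|/|D|.
\]
Since $|Y|=|AT/T|$, we have to show that $\Delta\ll|D|^{2/3}$. By Lemma \ref{lem:borel} we may assume $\Delta\ge16\beta$.

For $x\in D$ let $Y_x=\{y\in Y:yx\in D\}$. The identity
\[
(asa^{-1})(ag_1b)=ag_2b\qquad(a,b\in A)
\]
shows that each $y\in Y$ belongs to at least $|A|$ of the sets $Y_x$. So the mean of $|Y_x|$ over $x\in D$ is at least $\Delta$.

If $asa^{-1}$ fixes a point $\xi$, then $a$ sends one of the two fixed points of $s$ to $\xi$. Hence at most $2\beta$ elements of $Y$ fix a given point, and each $y\in Y$ shares a fixed point with at most $4\beta$ elements of $Y$. Let $\mathcal Q$ be the set of quadruples $(x,y_1,y_2,y_3)$ with $x\in D$ and $y_i\in Y_x$, such that no two of $y_1,y_2,y_3$ share a fixed point. By convexity,
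\[
|\mathcal Q|\ge\sum_{x\in D}\max\{|Y_x|-8\beta,0\}^3\ge|D|(\Delta/2)^3 .
\]
It now suffices to prove that the map
\[
\mathcal Q\to D\times D\times D,\qquad(x,y_1,y_2,y_3)\mapsto(y_1x,y_2x,y_3x)
\]
is at most two-to-one, for then $\Delta^3\le16|D|^2$.

Fix $(x,y_1,y_2,y_3)\in\mathcal Q$. We first check that $y_1,y_2,y_3$ are linearly independent. Certainly $y_1,y_2$ are. All three have the same non-zero trace, so a linear relation would have the form $y_3=(1-\lambda)y_1+\lambda y_2$, with $\lambda\ne0,1$. Put $u=y_1^{-1}y_2-1\ne0$. Then $y_2=y_1(1+u)$ and $y_3=y_1(1+\lambda u)$, so $u$ is nilpotent by Fact \ref{fact:linear}(b). Also $\Tr(y_1u)=\Tr(y_2)-\Tr(y_1)=0$. By Fact \ref{fact:linear}(c), $y_1$ fixes $\ker u$, and then so does $y_2$. This is a contradiction.

So the matrices $w$ with $\Tr(y_iw)=0$ for $i=1,2,3$ form a one-dimensional space. Let $w$ span it. By Fact \ref{fact:linear}(c), $w$ is not nilpotent. Suppose that $(x',y_1',y_2',y_3')\in\mathcal Q$ has the same image as our quadruple, and put $z=xx'^{-1}$. Then $y_i'=y_iz$, so $\Tr(y_i(z-1))=0$ for all $i$. Thus $z=1+\lambda w$ for some $\lambda$. Since $\det z=1$, Fact \ref{fact:linear}(b) leaves at most two values of $z$, and $z$ determines $(x',y_1',y_2',y_3')$.
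\end{proof}

\subsection{An almost invariant family of tori}

\begin{prop}\label{prop:small}
There exists an absolute constant $c_1>0$ such that every generating set $A$ of $G$ with $|A|<10^4q^2$ satisfies $|A^{(3)}|\ge c_1|A|^{6/5}$.
\end{prop}

\begin{proof}
With $\eps_0$ as in Theorem \ref{thm:weak}, fix an integer $j$ with $(1+\eps_0)^j\ge7$, and put
\[
m=3^j,\qquad\theta=10^{-7}/m .
\]
Let $A$ generate $G$, put $N=|A|$, and suppose that $|A^{(3)}|<c_1N^{6/5}$. We will show that $N\ge10^4q^2$ if $c_1$ is small enough. As $|A^{(3)}|\ge N$, we have $N>c_1^{-5}$. So we may assume that $N$ exceeds any given absolute constant.

Let $\cT$ be the finite set of tori that contain a generic element of $AA^{-1}$. If $c_1$ is small enough, then Lemmas \ref{lem:borel} and \ref{lem:generic} and Proposition \ref{prop:conj} give
\begin{equation}\label{eq:start}
\beta(A)\le N^{4/5},\qquad\cT\ne\emptyset,\qquad|AT/T|\le\theta N\quad\text{for all }T\in\cT .
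\end{equation}

\medskip\noindent\emph{Step 1: $\cT$ is small.}
Let $T\in\cT$. By \eqref{eq:start} and Cauchy--Schwarz, at least $N/\theta$ pairs $(a,a')\in A\times A$ have $a^{-1}a'\in T$. At least $N/(2\theta)$ of them have $a'\ne\pm a$, and such a pair determines $T$. Hence
\begin{equation}\label{eq:few}
|\cT|\le2\theta N .
\end{equation}

\medskip\noindent\emph{Step 2: $\cT$ is almost invariant under half of $A$.}
For $g$ in $\SL_2(\Fb)$ or $\PGL_2(\Fb)$ define
\[
\|g\|=\frac{|\{T\in\cT:gTg^{-1}\notin\cT\}|}{|\cT|}.
\]
Then $\|g^{-1}\|=\|g\|$ and $\|gh\|\le\|g\|+\|h\|$.

Let $T\in\cT$. By \eqref{eq:start}, all but at most $4\theta N$ elements $a\in A$ satisfy $|A\cap aT|\ge5$. For such an $a$ there is a generic $t\in T$ with $at\in A$. Then $ata^{-1}\in AA^{-1}$, and so $aTa^{-1}\in\cT$. Thus the mean of $\|a\|$ over $A$ is at most $4\theta$, and the set
\[
A'=\{a\in A:\|a\|\le8\theta\}
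\]
has at least $N/2$ elements.

Let $R$ be the image of $A'$ in $\PGL_2(\Fb)$, so that $|R|\ge N/4$. Since $|A'|>2\beta(A)$, the group $\langle R\rangle$ preserves no set of one or two points. By Theorem \ref{thm:dickson} there are a power $r$ of $p$, a conjugate $K$ of $\PGL_2(\F_r)$, and a subgroup $H\cong\PSL_2(\F_r)$ of index at most two in $K$, such that
\[
H\le\langle R\rangle\le K .
\]
As $N$ is large, $H$ is simple. Moreover $|\cT|\ge2$. Otherwise $A'$ would normalize the only member of $\cT$, and so preserve its pair of fixed points.

\medskip\noindent\emph{Step 3: $\cT$ is almost invariant under all of $H$.}
Let $\Omega\subseteq\PP^1$ consist of the fixed points of the tori in $\cT$. By \eqref{eq:few}, $|\Omega|\le N$. If $\|g\|<1/2$, then $g$ conjugates at least two members of $\cT$ into $\cT$, and so it sends three distinct points of $\Omega$ into $\Omega$. Therefore
\begin{equation}\label{eq:ball}
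|\{g\in\PGL_2(\Fb):\|g\|<1/2\}|\le N^6 .
\end{equation}
Put $X=H\cap(R\cup R^{-1}\cup\{1\})^{(3)}$. As $H$ has index at most two in $\langle R\rangle$, we have $|X|\ge|R|/2\ge N/8$, and $X$ generates $H$ by Schreier's lemma. Applying Theorem \ref{thm:weak} $j$ times, we find that
\[
X^{(m)}=H\qquad\text{or}\qquad|X^{(m)}|\ge(N/8)^7>N^6 .
\]
Every $g\in X^{(m)}$ has $\|g\|\le24m\theta<1/2$, so \eqref{eq:ball} excludes the second alternative. Hence $\|h\|<1/2$ for all $h\in H$.

By averaging, some $T\in\cT$ satisfies $hTh^{-1}\in\cT$ for at least half of the elements $h\in H$. Fact \ref{fact:subfield}(a) then gives $|\cT|\ge|H|/(4(r+1))\ge r^2/16$. Together with \eqref{eq:few}, this yields
\begin{equation}\label{eq:r}
r^2\le32\theta N .
\end{equation}

\medskip\noindent\emph{Step 4: excluding small subfields.}
Suppose that the image $g\in\PGL_2(\Fb)$ of some element of $A$ lies outside $K$. If $agb=a'gb'$ with $a,a',b,b'\in R$, then $a'^{-1}a\in K\cap gKg^{-1}$. By Fact \ref{fact:subfield}(b) and \eqref{eq:r},
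\[
|A^{(3)}|\ge|RgR|\ge\frac{(N/4)^2}{2(r+1)}\gg N^{3/2}.
\]
For small $c_1$ this contradicts our assumption. So $K$ contains the image of $A$, and therefore it contains $\PSL_2(\F_q)$. Comparing orders gives $q\le2r$. By \eqref{eq:r}, $q^2\le128\theta N\le10^{-4}N$.
\end{proof}

\section{Large sets whose triple product misses an element}\label{sec:example}

In this section $r$ is an odd prime power, $k=\F_r$, $q=r^3$, and $\chi$ is the quadratic character of $k^\times$. Let $\tr\colon\F_q\to k$ be the field trace. We regard $V=\F_q^2$ as a six-dimensional space over $k$, with the non-degenerate $G$-invariant alternating form
\[
\omega(u,v)=\tr(\det(u,v)).
\]
Unless stated otherwise, subspaces and dimensions are taken over $k$.

\subsection{Triples of Lagrangians}

A \emph{Lagrangian} is a three-dimensional subspace $\Lambda\subseteq V$ on which $\omega$ vanishes, so that $\Lambda^\perp=\Lambda$. An \emph{orientation} of $\Lambda$ is a non-zero element of $\bigwedge^3\Lambda$. The group $G$ acts on the set of oriented Lagrangians.

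\begin{defn}\label{def:sign}
Let $(\Lambda,o)$ and $(\Lambda',o')$ be oriented Lagrangians that meet in a line $ke$. Write $o=e\wedge u_1\wedge u_2$ and $o'=e\wedge u_1'\wedge u_2'$, with $u_i\in\Lambda$ and $u_i'\in\Lambda'$. Put
\[
[\Lambda,\Lambda']=\chi\big(-\det(\omega(u_i,u_j'))_{i,j=1,2}\big)\in\{\pm1\}.
\]
\end{defn}

The form $\omega$ induces a perfect pairing between $\Lambda/ke$ and $\Lambda'/ke$. So the determinant is non-zero, and it depends only on $e,o,o'$. Replacing $e$ by $\lambda e$ multiplies it by $\lambda^{-2}$. Thus the sign is well defined. It is symmetric and $G$-invariant, and multiplying one orientation by $\lambda$ multiplies it by $\chi(\lambda)$.

Signs of this kind are classical in the theory of the Weil representation, where their product around a triangle is expressed through the Maslov index (see \cite{LV}, and also \cite{Th}). The next lemma is the case in which that index vanishes for reasons of dimension. We give a direct proof.

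\begin{lem}\label{lem:maslov}
Let $\Lambda_0,\Lambda_1,\Lambda_2$ be oriented Lagrangians, any two of which meet in a line, with $\Lambda_0\cap\Lambda_1\cap\Lambda_2=0$. Then
\[
[\Lambda_0,\Lambda_1]\,[\Lambda_1,\Lambda_2]\,[\Lambda_2,\Lambda_0]=1 .
\]
\end{lem}

\begin{proof}
Take indices modulo $3$, and let $e_i$ span $\Lambda_{i+1}\cap\Lambda_{i+2}$. The vectors $e_{i+1},e_{i+2}\in\Lambda_i$ are independent, since the triple intersection is zero. So the orientation of $\Lambda_i$ can be written as $o_i=e_{i+1}\wedge e_{i+2}\wedge f_i$ with $f_i\in\Lambda_i$. Put $\lambda_i=\omega(e_i,f_i)$. Any two of the $e_i$ lie in a common Lagrangian, so $\omega(e_i,e_j)=0$.

The line $\Lambda_i\cap\Lambda_{i+1}$ is spanned by $e_{i+2}$, and
\[
o_i=e_{i+2}\wedge f_i\wedge e_{i+1},\qquad o_{i+1}=e_{i+2}\wedge e_i\wedge f_{i+1}.
\]
The determinant in Definition \ref{def:sign} is therefore
\[
\det\begin{pmatrix}\omega(f_i,e_i)&\omega(f_i,f_{i+1})\\0&\omega(e_{i+1},f_{i+1})\end{pmatrix}=-\lambda_i\lambda_{i+1}.
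\]
So the product of the three signs is $\chi\big((\lambda_0\lambda_1\lambda_2)^2\big)=1$.
\end{proof}

\subsection{Elements that move a Lagrangian to meet itself in a line}

Let $W=\ker(\tr)$, a plane in $\F_q$. Then $L=k\oplus W\subseteq\F_q^2$ is a Lagrangian. Put
\[
S=\{g\in G:\dim(L\cap gL)=1\}.
\]
Note that $S=S^{-1}$.

\begin{lem}\label{lem:count}
We have $|S|\ge r^8-O(r^7)$.
\end{lem}

\begin{proof}
Let $n(g)$ be the number of lines in $L\cap g^{-1}L$. Exactly $q$ elements of $G$ send a given non-zero vector of $V$ to another given one. Hence
\[
\sum_{g\in G}n(g)=(r^2+r+1)(r^3-1)q\ge r^8 .
\]
We have $n(g)=1$ on $S$, so it remains to show that the elements outside $S$ contribute $O(r^7)$. If $g\notin S$, then every line of $L\cap g^{-1}L$ lies in a plane of $L\cap g^{-1}L$. A plane contains $r+1$ lines. It is therefore enough to show that there are $O(r^6)$ pairs $(\Pi,g)$ in which $\Pi\subseteq L$ is a plane and $g\Pi\subseteq L$.

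Put $\Pi_0=0\oplus W$. For $0\ne u\in L$, the space $L\cap\F_qu$ equals $\Pi_0$ if $u\in\Pi_0$, and equals $ku$ otherwise. In particular, $\Pi_0$ is the only plane of $L$ that lies in an $\F_q$-line. So $g\Pi_0\subseteq L$ forces $g\Pi_0=\Pi_0$. Such a $g$ is triangular, and there are at most $q^2=r^6$ of these.

Each of the other $r^2+r$ planes $\Pi$ has a basis $u_0,v_0$ with $\det(u_0,v_0)\ne0$. An element $g$ with $g\Pi\subseteq L$ is determined by the vectors $u=gu_0$ and $v=gv_0$ of $L$, which satisfy $\det(u,v)=\det(u_0,v_0)$. For a given $u$, the possible $v$ lie in one coset of $L\cap\F_qu$. So there are at most $r^2\cdot r^2+r^3\cdot r=2r^4$ choices of $g$ for each such $\Pi$.
\end{proof}

\subsection{Two signs}

Fix a non-square $t\in k^\times$, and let
\[
h=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}\in G .
\]
Then $hL=L$, so $h\notin S$ and $hS=S$. The determinant of $h$ on $L$ is $t\cdot t^{-2}$, a non-square.

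\begin{defn}
A \emph{colouring} is a function $\kappa\colon L\setminus\{0\}\to\{\pm1\}$ such that
\[
\kappa(\lambda v)=\chi(\lambda)\kappa(v)\quad(\lambda\in k^\times),\qquad\kappa(hv)=-\kappa(v).
\]
Fix an orientation of $L$. Given a colouring, define for $g\in S$
\[
\mu(g)=[L,gL],\qquad\sigma(g)=\kappa(v)\kappa(gv).
\]
Here $gL$ carries the orientation transported by $g$, and $v$ is any non-zero vector of $L\cap g^{-1}L$.
\end{defn}

Colourings exist. Choose a basis of $L$ adapted to the decomposition $k\oplus W$, and let $\kappa_0(v)$ be the value of $\chi$ at the first non-zero coordinate of $v$. This is a colouring, because $h$ multiplies each coordinate by a non-square.

The value $\sigma(g)$ does not depend on the choice of $v$. From the properties listed after Definition \ref{def:sign} and from the definition of a colouring, we get for all $g\in S$
\begin{equation}\label{eq:rules}
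\begin{aligned}
\mu(g^{-1})&=\mu(g),&\qquad\mu(hg)&=-\mu(g),&\qquad\mu(-g)&=\chi(-1)\mu(g),\\
\sigma(g^{-1})&=\sigma(g),&\sigma(hg)&=-\sigma(g),&\sigma(-g)&=\chi(-1)\sigma(g).
\end{aligned}
\end{equation}

\begin{lem}\label{lem:triangle}
Let $g_1,g_2,g_3\in S$ with $g_1g_2g_3=1$. Then
\[
\mu(g_1)\mu(g_2)\mu(g_3)=1\qquad\text{or}\qquad\sigma(g_1)\sigma(g_2)\sigma(g_3)=1 .
\]
\end{lem}

\begin{proof}
Consider the oriented Lagrangians $\Lambda_0=L$, $\Lambda_1=g_1L$ and $\Lambda_2=g_1g_2L$. The pairs $(\Lambda_0,\Lambda_1)$, $(\Lambda_1,\Lambda_2)$ and $(\Lambda_2,\Lambda_0)$ are translates of $(L,g_1L)$, $(L,g_2L)$ and $(L,g_3L)$ respectively, orientations included. If $\Lambda_0\cap\Lambda_1\cap\Lambda_2=0$, then Lemma \ref{lem:maslov} gives the first alternative.

Otherwise let $v\ne0$ lie in all three. Then $v$, $g_3v=(g_1g_2)^{-1}v$ and $g_2g_3v=g_1^{-1}v$ all belong to $L$, and
\[
\sigma(g_3)=\kappa(v)\kappa(g_3v),\quad\sigma(g_2)=\kappa(g_3v)\kappa(g_2g_3v),\quad\sigma(g_1)=\kappa(g_2g_3v)\kappa(v).
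\]
The product of these three signs is $1$.
\end{proof}

\begin{prop}\label{prop:example}
Put $S_\pm=\{g\in S:\mu(g)=\sigma(g)=\pm1\}$. Both sets are symmetric, and
\[
1\notin S_-^{(3)},\qquad h\notin(S_+\cup\{1\})^{(3)} .
\]
For a suitable colouring, $|S_+|=|S_-|\ge\frac14r^8-O(r^7)$.
\end{prop}

\begin{proof}
By \eqref{eq:rules}, the two sets are symmetric and $h^{-1}S_+=S_-$. Lemma \ref{lem:triangle} gives $1\notin S_-^{(3)}$.

Next, $h\notin S_+\cup\{1\}$. If $h=g_1g_2$ with $g_i\in S_+$, then $h^{-1}g_1=g_2^{-1}$ lies in both $S_-$ and $S_+$, which is impossible. If $h=g_1g_2g_3$ with $g_i\in S_+$, then $(h^{-1}g_1)g_2g_3=1$. For this triple both products in Lemma \ref{lem:triangle} equal $-1$, which is again impossible.

Finally we choose the colouring. The group of linear maps of $L$ generated by $h$ and the scalars $k^\times$ acts by scalars on each of the two summands. So its orbits have at most $(r-1)^2$ elements. Multiply $\kappa_0$ by an independent uniform random sign on each orbit in $L\setminus\{0\}$. The result is again a colouring.

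Let $g\in S$, and let $v$ span $L\cap g^{-1}L$. Then $\sigma(g)=1$ with probability $1/2$, unless $v$ and $gv$ lie in the same orbit. The number of these exceptional $g$ is at most $(r^2+r+1)(r-1)^2q\le r^7$. The sign $\mu$ does not depend on the colouring, and by \eqref{eq:rules} it equals $1$ on exactly half of $S$. So the expectation of $|S_+|$ is at least $\frac12(\frac12|S|-r^7)$, and Lemma \ref{lem:count} completes the proof.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Apply Proposition \ref{prop:small} if $|A|<10^4q^2$, and Proposition \ref{prop:large} otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) We may assume that $A^{(3)}\ne G$. By the choice of $C$ we may also assume that $|A|$, and hence $q$, is large. If $|A|\le|G|^{5/6}$, then Theorem \ref{thm:growth} gives
\[
|A^{(3)}|\ge c|A|^{6/5}\ge|A|^{9/8}.
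\]

Now let $|A|>|G|^{5/6}$. Theorem \ref{thm:gowers}(b) gives $|A^{(2)}|\gg|G|$, and then Theorem \ref{thm:gowers}(a) gives
\[
|G\setminus A^{(3)}|\le\frac{|G|^3}{M|A^{(2)}||A|}\ll|G|^{5/6}.
\]
So $|A^{(3)}|\ge\frac45|G|$. On the other hand, choose $g\notin A^{(3)}$. Then $A^{(2)}\cap gA^{-1}=\emptyset$, and Theorem \ref{thm:gowers}(a) gives $|A|^3\le|G|^3/M\le3|G|^{8/3}$. Therefore
\[
\tfrac12|A|^{9/8}\le\tfrac12\,3^{3/8}|G|<\tfrac45|G|\le|A^{(3)}| .
\]

(b) Take $A=S_+\cup\{1\}$, as in Proposition \ref{prop:example}. Then $A$ is symmetric, $A^{(3)}\ne G$, and $|A|\ge(\frac14-o(1))|G|^{8/9}$ as $q\to\infty$. Proper subgroups of $G$ have order $O(q^2)$, so $A$ generates $G$ when $q$ is large. Since $4^{9/8}<5$, for large $q$ we have $|A^{(3)}|<|G|\le5|A|^{9/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pf}]
The upper bounds follow from Theorem \ref{thm:gowers}(a), since the preimage of a product-free set is product-free. For the lower bounds we may assume that $q=r^3$ is large. The set $S_-$ of Proposition \ref{prop:example} is symmetric and $1\notin S_-^{(3)}$, so it is product-free. It has $\gg q^{8/3}$ elements. If $q\equiv1\pmod4$, then $\chi(-1)=1$, and $S_-=-S_-$ by \eqref{eq:rules}. So its image in $\PSL_2(\F_q)$ is product-free as well.
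\end{proof}

\section{Further questions}\label{sec:questions}

Theorem \ref{thm:main} determines the best exponent that is uniform over all finite fields. It does not decide whether the factor $\frac12$ can be dropped.

\begin{quest}
Does \eqref{eq:dinai} hold with $\eps=1/8$ exactly, for all sufficiently large generating sets?
\end{quest}

The construction of \S\ref{sec:example} needs odd characteristic and a subfield of index three. In particular, it does not bear on the suggestion of \cite{BR} about prime fields.

\begin{quest}
Can the exponent $9/8$ be increased if $q$ is restricted to primes, or to powers of $2$?
\end{quest}

We do not claim that the exponent $6/5$ in Theorem \ref{thm:growth} is optimal. If $B$ is the upper triangular subgroup over a subfield and $w\in G$ is antidiagonal, then $A=B\cup\{w\}$ has $|A^{(3)}|\ll|A|^{3/2}$. This suggests the following question.

\begin{quest}
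Does every generating set $A$ of $\SL_2(\F_q)$ satisfy $|A^{(3)}|\gg\min\{|A|^{3/2},|G|\}$?
\end{quest}

\end{document}
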